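\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\po}{\preccurlyeq}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\N}{\mathcal N}
\newcommand{\Y}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\Mov}{\operatorname{Mov}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Comm}{\operatorname{Comm}}

\begin{document}

\title{On the measure equivalence rigidity of Artin-Tits groups of spherical type}
\author{Claude}
\date{Autonomous unpublished manuscript}
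\maketitle

\begin{abstract}
Let $A$ be an Artin-Tits group of type $D_n$, $E_6$, $E_7$, $E_8$, $H_3$ or $H_4$. We prove that every countable group which is measure equivalent to $A/Z(A)$ is virtually isomorphic to it, and that every free ergodic probability measure preserving action of $A/Z(A)$ is superrigid for orbit equivalence. Together with Kida's theorem for mapping class groups, this covers every irreducible spherical type of rank at least three except $F_4$. The proof uses no surface. It follows the central Garside elements of parabolic subgroups to infinity in the dual Garside structure, and recovers the Burau representation from their limits.
\end{abstract}

\section{Introduction}

Let $(A,\Sigma)$ be an Artin-Tits system. Thus $A$ is generated by the finite set $\Sigma$, with one relation $sts\cdots=tst\cdots$, having $m_{s,t}$ letters on each side, for each pair of distinct generators. We suppose that $A$ has \emph{spherical type} and is \emph{irreducible}: the Coxeter group $W=A/\langle\!\langle s^2\mid s\in\Sigma\rangle\!\rangle$ is finite and the Coxeter graph is connected. The \emph{rank} of $A$ is $n=|\Sigma|$. The center of $A$ is infinite cyclic, and we write $\bar A=A/Z(A)$.

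When $A$ is a braid group, $\bar A$ has finite index in the mapping class group of a punctured sphere. A guiding problem is to decide which theorems about mapping class groups remain true for the other types. Cumplido (2017) used parabolic subgroups in place of curve systems, and attached to each of them a \emph{central Garside element}, which plays the part of a Dehn twist. Cumplido, Gebhardt, Gonz\'alez-Meneses and Wiest (2019) then built an analogue of the curve complex from these elements. We are concerned with one of the strongest theorems that have been proved with the curve complex.

\begin{definition}
A \textbf{coupling} of two countable groups $G_1,G_2$ is a non-zero standard measure space $\Omega$ with a measure preserving action of $G_1\times G_2$, such that each factor acts freely with a fundamental domain of finite measure. If a coupling exists, the groups are \textbf{measure equivalent}. A group $G$ is \textbf{superrigid for measure equivalence} if every countable group measure equivalent to $G$ is \emph{virtually isomorphic} to $G$, that is, isomorphic up to finite index subgroups and finite normal subgroups.
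\end{definition}

For instance, any two lattices in a locally compact second countable group are measure equivalent, and so are any two infinite amenable groups.

\begin{theorem}[Kida, 2010]\label{kida}
The mapping class group of an orientable surface of genus $g$ with $p$ punctures is superrigid for measure equivalence if $3g+p\geq5$.
\end{theorem}

This applies to $\bar A$ in types $A_n$ and $B_n$ with $n\geq3$, and in type $D_4$ (see Soroko, 2021). Analogous theorems are known for $\mathrm{Out}(F_N)$ (Guirardel and Horbez, 2021) and for some two-dimensional Artin-Tits groups (Horbez and Huang, 2020). Our main result is the following.

\begin{theorem}\label{main}
Let $A$ be an Artin-Tits group of type $D_n$ ($n\geq4$), $E_6$, $E_7$, $E_8$, $H_3$ or $H_4$. Then:
\begin{enumerate}
\item $\bar A$ is superrigid for measure equivalence.
\item If a free ergodic probability measure preserving action of $\bar A$ is stably orbit equivalent to such an action of any countable group, then the two actions are virtually conjugate.
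\end{enumerate}
\end{theorem}

In rank two $\bar A$ is virtually free and the statement fails. So the only irreducible type left undecided is $F_4$. Our proof does not cover it, for the reason given in Remark~\ref{f4}.

Let $\Comm(\bar A)$ be the abstract commensurator of $\bar A$. We will deduce Theorem~\ref{main} from the next statement, with no need to compute this group.

\begin{theorem}\label{self}
Let $A$ be as in Theorem~\ref{main}, and let $\Omega$ be an ergodic coupling of $\bar A$ with itself. There is a measurable map $\Phi\colon\Omega\to\Comm(\bar A)$ with $\Phi((g,h)\omega)=h\Phi(\omega)g^{-1}$ almost everywhere.
\end{theorem}

Kida's proof relies on the hyperbolicity of the curve complex, on its boundary and on Nielsen-Thurston theory. We use no analogue of these tools. They are replaced by a counting argument. Chains of simple elements of the dual Garside structure have length at most $n$. On the other hand, each of $n-1$ commuting central Garside elements, acting through the coupling, splits off a new direct factor of this structure at infinity. The two counts match, and this forces the Burau representation to detect all the splittings. We obtain a family of projections, we show that they are the projections of a Burau representation, and we lift this information back to the group.

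Several ideas come from elsewhere. The reduction to self-couplings is due to Furman (1999), and the plan of recognizing twists first is that of Ivanov and Kida. Relations between dual normal forms and Burau matrices of braids were found by Calvez and Ito (2014), and Cooper and Long (1998) studied the action of these matrices on a Euclidean building. Our construction at infinity imitates the transverse buildings of a Euclidean building (see Caprace and L\'ecureux, 2011). Averaging along rays is the usual way of proving amenability of boundary actions (Adams, 1994).

The paper is organized as follows. Section 2 collects the background. Section 3 describes Garside structures at infinity, and Section 4 applies this to a coupling. In Section 5 we construct the projections and in Section 6 we identify them. Theorem~\ref{self} is proved in Section 7.

\section{Preliminaries about couplings and Garside theory}

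From now on, $A$ is as in Theorem~\ref{main}. Its Coxeter graph is a tree with $n\geq3$ vertices.

\begin{theorem}[Furman, 1999; see Kida, 2011, Section 3, and Bader, Furman and Sauer, 2013, Section 2 and Appendix A]\label{furman}
Let $G$ be a subgroup of a countable group $C$, such that every non-trivial element of $C$ has infinitely many $G$-conjugates. Suppose that every ergodic coupling of $G$ with itself has a $G\times G$-equivariant measurable map to $C$. Then both conclusions of Theorem~\ref{main} hold for $G$.
\end{theorem}

The group $\bar A$ embeds in the countable group $\Comm(\bar A)$ (Cumplido and Paris, 2019). It follows that a commensuration commuting with a finite index subgroup of $\bar A$ is trivial. Hence Theorem~\ref{self} implies Theorem~\ref{main}.

\subsection*{Central Garside elements}

For a non-empty connected subset $X\subseteq\Sigma$, let $\Delta_X$ be the classical Garside element of $A_X=\langle X\rangle$. The \textbf{central Garside element} $c_X$ is the positive generator of $Z(A_X)$. It is a power of the product of the elements of $X$, taken in any order (Brieskorn and Saito, 1972). In particular $c_{\{s\}}=s$.

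Two proper connected subsets are \emph{compatible} if one contains the other, or if they are disjoint and no edge joins them. Their central Garside elements then commute. A \textbf{nested set} is a set $\N$ of pairwise compatible proper connected subsets. We write $G_\N$ for the centralizer in $A$ of $\{c_X\mid X\in\N\}$, and $G_X$ for $G_{\{X\}}$. A \textbf{chain} is a nested set $X_1\subset\dots\subset X_{n-1}$ with $|X_k|=k$.

We use some elementary facts about nested sets (see Carr and Devadoss, 2006). Maximal nested sets have $n-1$ members, and the compatibility graph is connected. Let $\N$ be maximal, let $X\in\N$, and let $Y$ be the smallest member of $\N\cup\{\Sigma\}$ strictly containing $X$. Then $X$ is a component of $Y\setminus\{t\}$ for some $t$, and exactly one $s\in X$ lies in no smaller member of $\N$. The component $X'$ of $Y\setminus\{s\}$ containing $t$ is the \textbf{flip} of $X$. Replacing $X$ by $X'$ gives another maximal nested set.

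One can pass between any two chains by changing one member at a time. Indeed, the chains starting at $\{s\}$ are the linear extensions of the tree rooted at $s$, and changing $X_1$ moves the root along an edge.

\subsection*{The dual Garside structure and the Burau representation}

Order $\Sigma$ so that one class of the bipartition of the tree comes first. Let $\delta$ be the product of the generators in this order, and let $\bar\delta$ be its image in $W$. Put $\Bbbk=\mathbb Q(\sqrt5)$. The group $W$ acts on $\Bbbk^n$, with simple roots $e_s$ and scalar product $(e_s,e_t)=-2\cos(\pi/m_{s,t})$, $(e_s,e_s)=2$. Every root has the form $\pm\bar\delta^{j}e_s$ (Steinberg, 1959).

\begin{theorem}[Bessis, 2003; Brady and Watt, 2002, 2008]
The group $A$ has a Garside structure with Garside element $\delta$, whose prefix order $\po$ is a left-invariant lattice order. Its simple elements correspond bijectively to the prefixes of $\bar\delta$ for the reflection length $|\cdot|$, and the elements of $\Sigma$ are atoms. Let $\Mov(u)$ be the image of $1-u$ on $\Bbbk^n$. For simple elements, $\dim\Mov(u)=|u|$, and $u\po v$ if and only if $\Mov(u)\subseteq\Mov(v)$. If $u$, $v$ and $uv$ are simple, then $\Mov(uv)=\Mov(u)\oplus\Mov(v)$.
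\end{theorem}

Let $\cO=\Bbbk[[q]]$ and $\K=\Bbbk((q))$, with valuation $\ord$. Define a bilinear form $\chi$ by $\chi(e_s,e_s)=1$, and by $\chi(e_s,e_t)=(e_s,e_t)$, $\chi(e_t,e_s)=0$ for $s<t$. Put
\[H_q(x,y)=\chi(x,y)+q\chi(y,x).\]
As $2\chi(x,x)=(x,x)$, the form $\chi$ is non-degenerate on every subspace of $\Bbbk^n$. So $\K^n=V_X\oplus V^X$, where $V_X$ is spanned by the $e_s$ with $s\in X$, and $V^X=\{y\mid H_q(e_s,y)=0\text{ for all }s\in X\}$.

\begin{lemma}\label{burau}
There is a representation $\rho\colon A\to\mathrm{GL}_n(\Bbbk[q^{\pm1}])$, the Burau representation, with the following properties. We write $\Lambda(g)=\rho(g)\cO^n$.
\begin{enumerate}
\item An atom with root $\beta$ acts by $y\mapsto y-H_q(\beta,y)\beta$, and $\rho(\delta)=q\bar\delta$.
\item For simple elements, $\Lambda(u)$ has colength $|u|$ in $\cO^n$, and $u\po v$ if and only if $\Lambda(u)\supseteq\Lambda(v)$.
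\item If $\Lambda(g)=q^j\cO^n$, then $q^{-j}\rho(g)\in W$.
\item $\rho(c_X)$ is the identity on $V^X$ and is $\pm q^j$ on $V_X$, for some $j>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a subspace $U\subseteq\Bbbk^n$, define $R_Uy\in y+U[q]$ by requiring $\chi(u,R_Uy)+q\chi(y,u)=0$ for all $u\in U$. Substitution shows that $R_{U_1\oplus U_2}=R_{U_1}R_{U_2}$ when $\chi(U_2,U_1)=0$. For a root line we get the formula in (1), which is a reflection at $q=1$. Thus $R_{\Bbbk^n}$ is the ordered product of the $R_{\Bbbk e_s}$, and it equals $q\bar\delta$. In particular $\chi(x,(1-\bar\delta)y)=(x,y)$.

If $\delta=uw$ with $u,w$ simple, then $1-\bar\delta$ maps $\Mov(w)^\perp$ into $\Mov(u)$, and onto it by dimension. So $\chi(\Mov(w),\Mov(u))=0$. Hence $u\mapsto R_{\Mov(u)}$ respects all products of two simple elements that are simple. These relations present $A$, which gives $\rho$ and (1).

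At $q=0$, $R_U$ is a projection onto $U'=\{y\mid\chi(U,y)=0\}$. For $U=\Mov(u)$ its determinant is $(-q)^{|u|}$, so $\Lambda(u)=U'+q\cO^n$. This gives (2).

The generators satisfy $\rho(g)^*H_q\rho(g)=H_q$, where $*$ transposes and inverts $q$; this is Squier's form. If $N=q^{-j}\rho(g)$ lies in $\mathrm{GL}_n(\cO)$, so does $N^*=H_qN^{-1}H_q^{-1}$. Then $N$ is constant, equal to its value at $q=1$. This gives (3). Finally, (4) follows from (1) applied to $A_X$.
\end{proof}

\begin{lemma}\label{free}
If $X'$ is a flip of $X$, suitable powers of $c_X$ and $c_{X'}$ generate a free group of rank two.
\end{lemma}

\begin{proof}
Take $Y,s,t$ as above and put $Y_0=Y\setminus\{s,t\}$. The plane $V_Y\cap V^{Y_0}$ is the sum of the lines $V_{Y_0\cup s}\cap V^{Y_0}\subseteq V_X$ and $V_Y\cap V^{Y_0\cup s}\subseteq V^X$. These are eigenlines of $c_X$, and the eigenvalues have different valuations. The same holds for $c_{X'}$, with $t$ in place of $s$.

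At $q=1$ the four lines are spanned by the orthogonal projections of $e_s,e_t$ to the plane and by their perpendiculars. The projections are independent. They are not orthogonal, since the inverse of the Gram matrix of $Y$ has positive entries. So the four lines are distinct, and ping-pong on the Bruhat-Tits tree of the plane applies.
\end{proof}

\section{Splitting a Garside structure at infinity}

\begin{definition}
A \textbf{Garside semilattice} is a poset $L$ with meets and an automorphism $\delta$, satisfying three conditions. We have $x<\delta x$ for all $x$. For all $x,y$, we have $y\leq\delta^kx$ for some $k$. The intervals $[x,\delta x]$ have bounded finite cardinality. The \textbf{height} of $L$ is the greatest length of a totally ordered subset of such an interval.

A \textbf{realization} of $L$ in a finite-dimensional $\K$-vector space $V$ is a map $\Lambda$ to the $\cO$-lattices of $V$, such that $\Lambda(\delta x)=q\Lambda(x)$ and, for $y,y'\in[x,\delta x]$, we have $y\leq y'$ if and only if $\Lambda(y)\supseteq\Lambda(y')$.
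\end{definition}

The height is at least $1$, and at most $\dim V$ if there is a realization in $V$. By Lemma~\ref{burau}, $(A,\po)$ with $g\mapsto g\delta$ is a Garside semilattice of height $n$, realized in $\K^n$. The formula
\[d(x,y)=\min\{a+b\mid y\leq\delta^ax,\ x\leq\delta^by\}\]
defines a metric on $\bar L=L/\langle\delta\rangle$.

A \emph{normal path} is a sequence with $x_t\leq x_{t+1}\leq\delta x_t$ and $x_{t+1}\wedge\delta x_{t-1}=x_t$. Induction on $u$ gives $x_u\wedge\delta x_s=x_{s+1}$ for $s<u$, and then induction on $t$ gives
\begin{equation}\label{normal}
x_t=x_u\wedge\delta^{t-s}x_s\qquad(s\leq t\leq u).
\end{equation}
If $x_{t+1}=x_t$, all later steps are of this kind. If $x_{t+1}=\delta x_t$, all earlier steps are of this kind. The other steps are called \emph{strict}.

Given $x,y$, replace $y$ by its $\delta$-translate satisfying $x\leq y$ and $\delta x\not\leq y$. Then $(y\wedge\delta^tx)_{t\geq0}$ is the \emph{normal path from $x$ towards $y$}. It makes $d(x,y)$ strict steps and then stays at $y$. It follows that balls of a given radius in $\bar L$ have bounded cardinality, and that realizations reverse the order on all of $L$.

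A \textbf{ray} is an infinite normal path with strict steps. It is a geodesic in $\bar L$. Two families $(x_t)$, $(y_t)$ are \emph{$R$-parallel} if $\delta^{-R}x_t\leq y_t\leq\delta^Rx_t$ for all $t$, and \emph{parallel} if this holds for some $R$. For a parallelism class $\eta$ of rays, let $L^\eta$ be the set of \emph{germs} of its rays, that is, of rays up to equality for all large $t$. We order germs by comparing them for large $t$. By \eqref{normal}, distinct germs differ at all large times. Define
\[(Sx)_t=x_{t+1},\qquad (S'x)_t=\delta x_{t-1}.\]

\begin{proposition}\label{split}
There is a canonical decomposition $L^\eta=L'\times L''$, where $S$ acts only on $L'$ and $S'$ acts only on $L''$. Both $(L',S)$ and $(L'',S')$ are Garside semilattices. Their intervals are no larger than those of $L$, and the sum of their heights is at most the height of $L$.
\end{proposition}

\begin{proof}
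The termwise meet of two rays in $\eta$ is a normal path parallel to them, so its steps are eventually strict. Hence $L^\eta$ has meets. Evaluation at a large time embeds any finite subset of an interval $[x,\delta x]$ of $L^\eta$ in an interval of $L$. So $L^\eta$, with $\delta=SS'$, is a Garside semilattice obeying the bounds of $L$.

By \eqref{normal}, $S^ax\wedge S'^bx=x$ for $a,b\geq0$. Suppose that $\delta^{-r}y\leq x\leq\delta^ry$ and $a,b\geq r$. Then
\[S'^ax\wedge S^by\leq S'^{a+r}(S^ry)\wedge S^{b-r}(S^ry)=S^ry,\]
and symmetrically this meet is at most $S'^rx$. So $x*y=S'^ax\wedge S^by$ is independent of large $a,b$. The operation $*$ is monotone, and satisfies $x*x=x$ and $(S'x)*y=x*y=x*(Sy)$. We also have
\begin{equation}\label{sandwich}
S'^{-r}x\leq x*y\leq S'^rx,\qquad S^{-r}y\leq x*y\leq S^ry.
\end{equation}
Hence $(x*y)*z=x*z=x*(y*z)$. For a fixed germ $o$, the map $x\mapsto(x*o,o*x)$ is therefore an order isomorphism onto a product, with inverse $*$. The fibers of the two projections do not depend on $o$. The remaining claims follow, since $[x,\delta x]$ becomes $[x,Sx]\times[x,S'x]$.
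\end{proof}

Suppose that $L$ is realized in $V$. A ray is \textbf{linear} if there are a decomposition $V=E\oplus E'$ into non-zero subspaces, and lattices in them, such that $\Lambda(x_t)=\Lambda_E\oplus q^t\Lambda_{E'}$ for large $t$. The subspace $E$ depends only on the parallelism class.

\begin{lemma}\label{linear}
Let $L$ be realized in $V$.
\begin{enumerate}
\item If the heights of $L'$ and $L''$ add up to $\dim V$, then $\eta$ contains a linear ray.
\item If $\eta$ contains a linear ray, then $L'$ and $L''$ have canonical realizations $\Lambda'$ in $V/E$ and $\Lambda''$ in $E$. Identifying $V/E$ with any complement of $E$, every germ $y$ satisfies $\Lambda(y_t)=\Lambda''(y)\oplus q^t\Lambda'(y)$ for large $t$.
\item If $\dim V\leq2$, then $\Lambda$ is injective. If $\dim V=2$, it identifies $\bar L$ isometrically with a subtree of the Bruhat-Tits tree.
\end{enumerate}
\end{lemma}

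\begin{proof}
(1) Some interval $[x,Sx]\times[x,S'x]$ contains a grid $\{0,\dots,a\}\times\{0,\dots,b\}$ with $a+b=\dim V$. Evaluate it at a large time $t$, and call its lattices $\Lambda_{i,j}$. Every step of the grid has colength one and the lattices are distinct, so $\Lambda_{i,j}=\Lambda_{i+1,j}+\Lambda_{i,j+1}$. Descending induction gives $\Lambda_{0,0}=\Lambda_{a,0}+\Lambda_{0,b}$, that is,
\[\Lambda(x_t)=\Lambda(x_{t+1})+q\Lambda(x_{t-1}).\]
As in \eqref{normal}, $\Lambda(x_u)+q\Lambda(x_s)=\Lambda(x_{s+1})$ for large $s<u$. So $\Lambda(x_s)/\Lambda(x_u)$ has $a$ generators, is killed by $q^{u-s}$ and has length $a(u-s)$. It is thus free over $\cO/q^{u-s}$. As $\cO$ is complete, $\Lambda(x_s)/\bigcap_u\Lambda(x_u)\cong\cO^a$, and any splitting shows that the ray is linear.

(2) The lattices $\Lambda(y_t)\cap E$ decrease, and the images of $q^{-t}\Lambda(y_t)$ in $V/E$ increase. Both sequences are bounded, by parallelism. So they stabilize at some time $s$, to $\Lambda''(y)$ and $\Lambda'(y)$. Then $\Lambda(y_t)=\Lambda''(y)+q^{t-s}\Lambda(y_s)$, which gives the formula for large $t$. The map $\Lambda'$ is $S'$-invariant and $\Lambda''$ is $S$-invariant. By \eqref{sandwich} they factor through $L'$ and $L''$. The formula shows that they are realizations.

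(3) In dimension one there is no strict step, so $\bar L$ is a point. In dimension two a strict step is an edge of the tree. Two consecutive strict steps do not backtrack, since $x_{t+1}$ and $\delta x_{t-1}$ are distinct elements of $[x_t,\delta x_t]$.
\end{proof}

Let $L$ be realized in $V=V_1\oplus\dots\oplus V_r$, with $1\leq\dim V_i\leq2$, and fix lattices $\Lambda_i\subset V_i$. Let $\epsilon_1,\dots,\epsilon_r$ be the basis of $\Z^r$ and $\one$ their sum. A \textbf{wall} is an order preserving map $f\colon\Z^r\to L$ such that
\[f(m+\one)=\delta f(m),\qquad\Lambda(f(m))=\textstyle\bigoplus_i q^{m_i}\Lambda_i.\]
The paths $t\mapsto f(m+t\epsilon_i)$ are normal. Indeed, $f(m+\epsilon_i)\wedge\delta f(m-\epsilon_i)$ lies in $[f(m),\delta f(m)]$ and its lattice contains $\Lambda(f(m))$.

\begin{lemma}\label{walls}
Two parallel walls with the same lattices $\Lambda_i$ are equal.
\end{lemma}

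\begin{proof}
For $r=1$ this is Lemma~\ref{linear}(3). For $r>1$, the rays in direction $\epsilon_1$ of both walls are linear and lie in one class $\eta$. Their germs give two maps $\Z^r\to L'\times L''$. The components in $L'$ agree by Lemma~\ref{linear}(3). The components in $L''$ are parallel walls $\Z^{r-1}\to L''$, so they agree by induction. Hence the walls agree at $m+t\epsilon_1$ for large $t$. An element of $[\delta^{-1}y,y]$ is determined by its lattice, so they agree for all $t$.
\end{proof}

\section{Finding invariant subspaces}

A \emph{$G$-space} is a standard probability space $(\Xi,\mu)$ with a measure preserving action of a countable group $G$. An \emph{extension} is a $G$-space with an equivariant measure preserving map to $\Xi$. A \emph{$G$-field} is a measurable family of structures over $\Xi$, with an action of $G$ by isomorphisms between fibers. Statements are meant almost everywhere. Actions need not be ergodic, so dimensions and other discrete data may depend on the point. A family of measurable functions is \emph{tight} if it is bounded in probability.

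\begin{definition}
Consider a $G$-field of metric spaces with a measurable section $v$. An element $z\in G$ is \textbf{bounded} over a $z$-invariant set $\Y$ if the functions $d(z^kv(\xi),v(z^k\xi))$, $k\in\Z$, are tight on $\Y$. For a field of $\K$-vector spaces, we apply this to the lattices up to homothety, with the metric $d$.
\end{definition}

This does not depend on $v$. Up to null sets there is a largest such $\Y$. It is invariant under the centralizer of $z$, and it pulls back to the corresponding set in any extension. If it is null, we say that $z$ is \emph{nowhere bounded}.

We will use $G$-fields $L=L_1\times\dots\times L_r$, where each $L_i$ is a $G$-field of Garside semilattices with uniformly bounded intervals. Boundedness then refers to $\bar L=\prod\bar L_i$. Let $\varpi$ be the unitary representation of $G$ on $\int^\oplus\ell^2(\bar L_\xi)\,d\mu$. We call $L$ \textbf{tempered} if
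\[\|\varpi(g_1)+\dots+\varpi(g_N)\|\leq2\sqrt N\]
whenever $g_1,\dots,g_N$ freely generate a free subgroup. This passes to subgroups and invariant subsets. It also passes to extensions: replace a vector by its conditional $L^2$-norm and use the Cauchy-Schwarz inequality.

\begin{lemma}\label{tempered}
Let $L$ be tempered, and let $z,w\in G$ generate a free group of rank two.
\begin{enumerate}
\item The element $z$ is nowhere bounded.
\item Suppose that $\bar L$ is equivariantly a subtree of the Bruhat-Tits tree of a field of planes $\Pi$. Then no field of lines $\ell\subset\Pi$ over a set $\Y$ of positive measure satisfies $g\ell(\xi)=\ell(g\xi)$ for all $g\in\langle z\rangle\cup\langle w\rangle$ and $\xi\in\Y\cap g^{-1}\Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any measure preserving transformation and any set $\Y$, there are infinitely many positive times at which a subset of measure at least $\mu(\Y)^2/2$ returns to $\Y$. Using this twice, we find increasing positive sequences $k_i,l_i$ such that, with $g_i=z^{k_i}w^{l_i}$,
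\[\mu\{\xi\mid \xi,\ w^{l_i}\xi,\ g_i\xi\in\Y\}\geq\varepsilon=\mu(\Y)^4/8.\]
The $g_i$ freely generate a free group.

(2) Follow the geodesic from $v(\xi)$ to the end $\ell(\xi)$. If it stays in $\bar L_\xi$, let $\psi_R(\xi)$ be the normalized indicator function of its first $R$ vertices. Otherwise let it be the indicator function of its last vertex in $\bar L_\xi$, which does not depend on $v(\xi)$. Put $\psi_R=0$ outside $\Y$. Then $\|\psi_R\|\leq1$ and $\liminf_R\langle\varpi(g_i)\psi_R,\psi_R\rangle\geq\varepsilon$. So $N\varepsilon\leq2\sqrt N$ for all $N$, a contradiction.

(1) Suppose that $z$ is bounded over a set $\Y_0$ of positive measure. Choose $m>0$ such that $\Y=\Y_0\cap w^m\Y_0$ has positive measure. Construct the $g_i$ with $w$ replaced by $w^mzw^{-m}$, which is bounded over $w^m\Y_0$. By tightness there is $R$, independent of $i$, such that $d(g_iv(\xi),v(g_i\xi))\leq R$ with probability at least $\varepsilon/2$. Let $\psi$ and $\psi'$ be the indicator functions of $v$ and of its $R$-ball. Then $\langle\varpi(g_i)\psi,\psi'\rangle\geq\varepsilon/2$ for all $i$, again a contradiction.
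\end{proof}

\begin{proposition}\label{refine}
Let $L=L_1\times\dots\times L_r$ be tempered, let $z\in G$ be nowhere bounded, and let $C$ be its centralizer. On some extension of the $C$-space $\Xi$, there is a $C$-invariant choice of an index $i$ and of a class $\eta$ of rays in $L_i$. Replacing $L_i$ by the two factors of $L_i^\eta$ gives a tempered $C$-field with $r+1$ factors.
\end{proposition}

\begin{proof}
After partitioning $\Xi$ into $C$-invariant sets, we may suppose that $z$ is nowhere bounded on a fixed $\bar L_i$. Take a section $v$ of $L_i$. Let $r^k(\xi)$ be the normal path from $v(\xi)$ towards $z^{-k}v(z^k\xi)$. For $h\in C$, put $r^k_h(\xi)=h^{-1}r^k(h\xi)$.

Let $a_h(\xi)$ be least such that $\delta^{-a_h}v(\xi)\leq h^{-1}v(h\xi)\leq\delta^{a_h}v(\xi)$. As $h$ commutes with $z$, the targets of $r^k_1(\xi)$ and $r^k_h(\xi)$ are at distance at most $2a_h(z^k\xi)$. The formula for normal paths then shows that these two paths are $(a_h(\xi)+2a_h(z^k\xi))$-parallel. This bound is tight as $k$ varies.

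Consider the space of pairs $(\xi,(r_h)_{h\in C})$, where $r_h$ is a normal path starting at $h^{-1}v(h\xi)$. Its fibers over $\Xi$ are compact and metrizable. The group $C$ acts by fiberwise homeomorphisms, $g(\xi,(r_h))=(g\xi,(gr_{hg}))$. Each section $\xi\mapsto(r^k_h(\xi))_h$ is equivariant, so it carries $\mu$ to an invariant measure $\mu_k$.

As $z$ is not bounded, there are $\varepsilon>0$ and exponents $k_j$ such that $r^{k_j}$ has at least $j$ strict steps with probability at least $\varepsilon$. Take a weak limit of the $\mu_{k_j}$ among the measures projecting to $\mu$. For this invariant measure, the $r_h$ are almost surely parallel, and they are rays with probability at least $\varepsilon$. Restrict to this invariant event, and divide by the density of its projection to $\Xi$, which is an invariant function. We get an extension of an invariant subset of positive measure, with an invariant class $\eta$. Repeating this on the complement, we exhaust $\Xi$.

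The sets $L_i^\eta$ are countable, so they form a measurable field. Choose measurably a ray $(x_t)$ for each point of $L_i^\eta/\langle S,S'\rangle$. Let $J_R$ send this point to the normalized indicator function of $\{x_0,\dots,x_{R-1}\}\subset\bar L_i$. Two choices for the same point differ in finitely many vertices of $\bar L_i$. Rays chosen for different points share only finitely many vertices. Indeed, if $x_t=\delta^jy_{t'}$ infinitely often, then $j$ and $t-t'$ are bounded by parallelism, and \eqref{normal} makes $x$ a translate of $y$ by $\langle S,S'\rangle$.

Thus, on bounded vectors supported on finitely many sections, $J_R$ is asymptotically isometric and asymptotically equivariant as $R\to\infty$. The norm inequality passes to the limit.
\end{proof}

We now fix an ergodic coupling $\Omega$ of $\bar A$ with itself. Let $\Gamma$ be the kernel of the homomorphism $A\to\Z$ sending each generator to $1$. It is torsion-free, and it embeds in $\bar A$ as a normal subgroup of finite index. Let $\Gamma$ act on $\Omega$ through the second factor, and put
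\[\Xi=\Gamma\backslash\Omega,\qquad L^{(0)}=\Gamma\backslash(\Omega\times A),\qquad V=\Gamma\backslash(\Omega\times\K^n).\]
Here $\Gamma$ acts on $A$ by left multiplication and on $\K^n$ by $\rho$. The first factor makes $\Xi$ an $A$-space, once its measure is normalized, and makes $L^{(0)}$ an $A$-field realized in $V$.

This field is tempered. Indeed, $\Gamma$ acts freely on $A/\langle\delta\rangle$ with $n$ orbits, so $\varpi$ is a sum of $n$ copies of $L^2(\Omega)$. This is a multiple of the regular representation of $\bar A$, where the inequality holds (Akemann and Ostrand, 1976).

\begin{proposition}\label{tower}
Let $X_1,\dots,X_{n-1}$ be a maximal nested set, in any order, and put $G_j=G_{\{X_1,\dots,X_j\}}$. On successive extensions of $\Xi$ there are tempered $G_j$-fields $L^{(j)}$ with $j+1$ factors. Each is obtained from the previous one by splitting a factor along an invariant class of linear rays. The factors of $L^{(j)}$ are realized in the $j+1$ quotients of a $G_j$-invariant filtration of $V$. Moreover, $c_{X_1}$ is bounded on both quotients of the first filtration.
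\end{proposition}

\begin{proof}
The group $G_{j-1}$ contains the central Garside elements of $X_j$ and of its flip. By Lemmas~\ref{free} and \ref{tempered}(1), $c_{X_j}$ is nowhere bounded on $L^{(j-1)}$. So Proposition~\ref{refine} produces $L^{(j)}$.

The sum of the heights of the factors starts at $n$ and does not increase. At the end it is at least $n$, since there are $n$ factors. So it is constant. By induction on $j$, every factor is realized in a space whose dimension is its height, and Lemma~\ref{linear} applies at each step.

If $c_{X_1}$ were not bounded on $L^{(1)}$, we could apply Proposition~\ref{refine} to it once more, over a $G_1$-invariant set. Continuing as before, we would end with $n+1$ factors, which is impossible. Realizations do not increase distances, so the last claim follows.
\end{proof}

\begin{corollary}\label{data}
On some extension $\Xi^+$ of the $A$-space $\Xi$, the following hold.
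\begin{enumerate}
\item For every proper connected $X$, there is a $G_X$-invariant field of subspaces $0\neq E_X\neq V$ such that $c_X$ is bounded on $E_X$ and on $V/E_X$.
\item Let $\N$ be maximal, let $X\in\N$ have flip $X'$, and put $G=G_{\N\setminus X}$. Then $V$ has a two-dimensional $G$-invariant subquotient $\Pi$ on which $c_X$ is nowhere bounded. A $c_X$-invariant field of lines in $\Pi$ and a $c_{X'}$-invariant one agree only on a null set. In particular, $\Pi$ is irreducible over every invariant set of positive measure.
\end{enumerate}
\end{corollary}

\begin{proof}
An extension of $\Xi$ for a subgroup $G\leq A$ is dominated by an extension for $A$, namely the relatively independent product over $\Xi$ of its translates indexed by $A/G$. Choose $\Xi^+$ dominating all the finitely many extensions given by Proposition~\ref{tower}.

For (1), put $X$ first in the order. For (2), put $X$ last and consider $L^{(n-2)}$. One factor is realized in a plane $\Pi$ and the others in lines. By Lemma~\ref{linear}(3), $\bar L^{(n-2)}$ is a subtree of the tree of $\Pi$. Now apply Lemmas~\ref{free} and \ref{tempered}.
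\end{proof}

\section{Diagonalizing central Garside elements}

The subspace $E_X$ could a priori lack an invariant complement, as happens for a unipotent matrix. In this section we exclude this. We work over $\Xi^+$, and subspaces are measurable fields of subspaces.

Suppose that $z$ is bounded on a non-zero invariant subquotient $U$ of $V$, and choose measurable lattices in $U$. The valuations of the elementary divisors of $z^k\colon U_\xi\to U_{z^k\xi}$ are functions of $(k,\xi)$ with tight differences. We call their class modulo tight families the \emph{scale} of $U$. It does not depend on the lattices. Estimating the norms of $z^k$ and of its inverse gives two facts:
\begin{itemize}
\item Every non-zero invariant subquotient of $U$ has the same scale as $U$.
\item If $V$ is a sum of countably many invariant subspaces with a common scale, or embeds in a product of such quotients, then $z$ is bounded on $V$.
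\end{itemize}

\begin{lemma}\label{unique}
Let $z$ be nowhere bounded on $V$. Suppose that $V=U\oplus U'$, with $z$ preserving each summand and bounded on it. Then every $z$-invariant subspace $E$ equals $(E\cap U)\oplus(E\cap U')$, and the pair $\{U,U'\}$ is unique.
\end{lemma}

\begin{proof}
The quotient of $E$ by $(E\cap U)\oplus(E\cap U')$ is a subquotient of both $U$ and $U'$. Where it is non-zero, the two scales agree and $z$ is bounded on $V$. So it vanishes. For the same reason, if $z$ is bounded on $E$, then $E$ lies in $U$ or in $U'$.
\end{proof}

\begin{lemma}\label{length}
Let $\N$ be a nested set, possibly empty. Consider a $G_\N$-invariant filtration of $V$ over an invariant set.
\begin{enumerate}
\item If $X\notin\N$ and $\N\cup\{X\}$ is nested, then at almost every point $E_X$ induces a proper non-zero subspace in some quotient of the filtration.
\item The filtration has at most $|\N|+1$ non-zero quotients.
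\end{enumerate}
\end{lemma}

\begin{proof}
Complete $\N\cup\{X\}$ to a maximal nested set, and take $\Pi$ from Corollary~\ref{data}. Being irreducible for a subgroup of $G_\N$, it is isomorphic to a subquotient of one quotient $U$ of the filtration. So $c_X$ is nowhere bounded on $U$, and $U$ is a subquotient neither of $E_X$ nor of $V/E_X$. This gives (1). We can therefore lengthen the filtration $n-1-|\N|$ times, which gives (2).
\end{proof}

\begin{proposition}\label{complement}
Every $E_X$ has a $G_X$-invariant complement.
\end{proposition}

\begin{proof}
Say that $X$ is \emph{split} at the points of the largest $G_X$-invariant set over which such a complement exists. Let $X\neq Y$ be compatible. By Lemma~\ref{length}, the filtration
\[0\subseteq E_X\cap E_Y\subseteq E_X\subseteq E_X+E_Y\subseteq V\]
has exactly three non-zero quotients. In particular $E_X\neq E_Y$.

We claim that $X$ is split wherever neither of $E_X,E_Y$ contains the other. At such a point, $E_X\cap E_Y=0$ or $E_X+E_Y=V$. Consider the first case; the second is dual. Let $U$ be $E_Y$ where $E_X\cap E_Y=0$, and $0$ elsewhere. Each $G_X$-translate of $U$ is $c_X$-invariant and embeds in $V/E_X$, so it has the scale of $V/E_X$. As $c_X$ is nowhere bounded on $V$, the sum $U^+$ of these translates is a proper subspace. By Lemma~\ref{length}(2), $E_X$ and $V/E_X$ are irreducible for $G_X$. Where $U^+\neq0$ we therefore have $U^++E_X=V$, and then $U^+\cap E_X=0$. This proves the claim.

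Where $Y$ is split, the same argument applies to a complement of $E_Y$. Two complementary proper subspaces cannot both be comparable with $E_X$ for inclusion. So $X$ is split wherever $Y$ is. By connectedness of the compatibility graph, at almost every point either all subsets are split or none is.

Suppose that none is. Then compatible subsets have strictly nested subspaces, so their dimensions differ. Take a path $s,t,u$ in the Coxeter graph and a chain with $X_3=\{s,t,u\}$ (for $n=3$ this set is $\Sigma$). The sets $X_3,\dots,X_{n-1}$ use $n-3$ of the dimensions $1,\dots,n-1$. They are compatible with each of
\[\{s\},\quad\{s,t\},\quad\{t\},\quad\{t,u\},\quad\{u\}.\]
These five sets form a cycle in the compatibility graph, and it cannot be colored with the two remaining dimensions.
\end{proof}

So $c_X$ determines an unordered decomposition of $V$ into two summands. Applying the uniqueness in Lemma~\ref{unique} on the relatively independent product $\Xi^+\times_\Xi\Xi^+$, we see that it is defined over $\Xi$. By conjugation, every conjugate of $c_X$ has such a decomposition. We regard these as decompositions of $\K^n$ depending on $\omega\in\Omega$. By uniqueness again, they are equivariant under both copies of $\bar A$.

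\begin{lemma}\label{chain}
For a chain $X_1\subset\dots\subset X_{n-1}$, we have almost everywhere a decomposition into lines $V=\ell_1\oplus\dots\oplus\ell_n$ such that the summands of $c_{X_k}$ are $\ell_1+\dots+\ell_k$ and $\ell_{k+1}+\dots+\ell_n$. The summands of the flip $c_{X_k'}$ cut the plane $\ell_k+\ell_{k+1}$ in two lines different from $\ell_k,\ell_{k+1}$, and each other $\ell_i$ lies in one of them.
\end{lemma}

\begin{proof}
By Lemma~\ref{unique}, the decompositions attached to a nested set $\N$ have a common refinement. By Lemma~\ref{length}, it has exactly $|\N|+1$ pieces. The chain thus gives $n$ lines. Omitting $X_k$ merges exactly two of them into a plane $\Pi_k$, which is isomorphic to the subquotient in Corollary~\ref{data}(2). Hence $c_{X'_k}$ cuts $\Pi_k$ into two new lines and respects the other $n-2$ lines.

Regard $\Pi_k$ as an edge joining two of the $n$ lines. It is the only edge crossing the bipartition defined by $X_k$. So these $n-1$ edges form a tree, and the bipartitions are its edge cuts. It remains to see that $\Pi_k$ and $\Pi_l$ have no common vertex if $|k-l|\geq2$, as the tree is then a path with its edges in order.

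Suppose that $\Pi_k=\ell+\ell'$ and $\Pi_l=\ell'+\ell''$. Then $\ell$ lies in a summand of $c_{X_l'}$, while $\ell'$ and $\ell''$ do not. Flip $X_k$. The two new lines of $\Pi_k$ do not lie in a summand of $c_{X_l'}$ either. So three lines of the new nested set fail to do so. But $X_l'$ is still the flip of $X_l$ in that set, so only two can fail.
\end{proof}

For a conjugate $a$ of a generator, let $\pi_a=\pi_a(\omega)$ be the projection onto its one-dimensional summand $L_a$ along the other summand $F_a$. For $g\in A$ and $s\in\Sigma$ we write $\pi_s(g)$, $L_s(g)$, $F_s(g)$ when $a=gsg^{-1}$.

\begin{corollary}\label{config}
For almost every $\omega$ and every $g\in A$:
\begin{enumerate}
\item If $m_{s,t}=2$, then $\pi_s(g)\pi_t(g)=0$.
\item If $m_{s,t}\geq3$, then $L_s(g)+L_t(g)$ is a plane with complement $F_s(g)\cap F_t(g)$. Both depend only on the coset $g\langle s,t\rangle$. In this plane, $\pi_s(g)$ and $\pi_t(g)$ have no common eigenline.
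\item For a path $s,t,u$, the lines $L_s(g),L_t(g),L_u(g)$ are independent, and so are the three hyperplanes.
\end{enumerate}
Moreover, the lines $L_a$ span $\K^n$.
\end{corollary}

\begin{proof}
By equivariance we may take $g=1$. In (1), the two projections commute and their common refinement has three pieces. For (2) and (3), apply Lemma~\ref{chain} with $k=1$ and $k=2$ to a chain starting with $\{s\}\subset\{s,t\}$, followed in (3) by $\{s,t,u\}$. The decomposition attached to $X_2,\dots,X_{n-1}$ does not change on conjugating by $\langle s,t\rangle$. The last claim is Lemma~\ref{length}(2) for $\N=\emptyset$.
\end{proof}

\section{Recognizing the Burau representation}

\begin{proposition}\label{cocycle}
There are a ring homomorphism $\theta\colon\Bbbk[q^{\pm1}]\to\K$ with $\ord\theta(q)\neq0$, and a measurable map $M\colon\Omega\to\mathrm{PGL}_n(\K)$, such that, with $T=\theta\circ\rho$,
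\[M((g,h)\omega)=\rho(h)\,M(\omega)\,T(g)^{-1}.\]
\end{proposition}

To prove it, fix $\omega$ as in Corollary~\ref{config}. For adjacent $s,t$ there is a unique pair $\nu_{st}(g)=(\lambda,\mu)$ of non-zero scalars such that
\[L_t(gs)=\bigl(1+(\lambda-1)\pi_s(g)\bigr)L_t(g),\qquad F_t(gs)=\bigl(1+(\mu-1)\pi_s(g)\bigr)F_t(g).\]
Put $(\lambda,\mu)^*=(\mu,\lambda)$.

\begin{lemma}\label{rules}
The following rules hold.
\begin{enumerate}
\item[(R1)] If $hsh^{-1}=s'$ and $hth^{-1}=t'$ are generators, then $\nu_{st}(gh)=\nu_{s't'}(g)$.
\item[(R2)] For a path $t,s,u$, we have $\nu_{su}(g)=\nu_{st}(g)^*$.
\item[(R3)] For a path $s,t,u$, we have $\nu_{st}(gu)=\nu_{st}(g)$.
\item[(R4)] If $m_{s,t}=3$, then $\nu_{st}(gs^{-1})=\nu_{st}(g)^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(R1) holds by definition. Transposing all projections preserves (1)--(3) of Corollary~\ref{config} and turns $(\lambda,\mu)$ into $(\mu^{-1},\lambda^{-1})$. So it suffices to check one coordinate of each other rule.

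(R2) We have $L_t(g)\subseteq F_u(g)$ and $L_t(gs)\subseteq F_u(gs)$. Hence $(\lambda_{st}/\mu_{su}-1)\pi_s(g)$ maps $L_t(g)$ into $F_u(g)$. As $\pi_s(g)L_t(g)=L_s(g)\not\subseteq F_u(g)$, we get $\lambda_{st}=\mu_{su}$.

(R3) Write a generator of $L_t(g)$ as $y_s+y_u+y_0$, with terms in $L_s(g)$, $L_u(g)$ and $F_s(g)\cap F_u(g)$. All three are non-zero. The line $L_t(gsu)=L_t(gus)$ contains both
\[\lambda_{st}(g)y_s+\lambda_{ut}(gs)y_u+y_0\quad\text{and}\quad\lambda_{st}(gu)y_s+\lambda_{ut}(g)y_u+y_0.\]

(R4) By (R1) with $h=sts$, we may suppose that $s$ has another neighbor $u$. Let $U=L_s(g)+L_t(g)$ and $\pi=\pi_s(g)$, and let $y$ span $L_u(g)$. Then $y\notin U$. For $h\in\langle s,t\rangle$, the line $L_u(gh)$ has a unique vector $y(h)$ in $y+U$. We have $y(ht)=y(h)$ and $y(hs)-y(h)\in L_s(gh)$. Also $y(s)=y+(\mu-1)\pi y$, where $\mu=\lambda_{su}(g)=\mu_{st}(g)$.

Put $w=y(sts)-y(s)\in L_s(gst)=L_t(g)$. Since $y(sts)\in F_t(gsts)=F_s(g)$, we get $\pi w=-\mu\pi y\neq0$. Therefore
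\[y(sts)-y=w+(\mu^{-1}-1)\pi w.\]
On the other hand $y(sts)=y(tst)=y(ts)$, so this vector lies in $L_s(gt)=L_t(gs^{-1})$. This says that $\lambda_{st}(gs^{-1})=\mu$.
\end{proof}

\begin{lemma}\label{constant}
There is $p\in\K^*$ such that $\nu_{st}(g)=(-p,-p)$ for all adjacent $s,t$ and all $g$.
\end{lemma}

\begin{proof}
We first show that $\nu_{st}=\nu_{st}^*$ when $m_{s,t}=3$. All such ordered pairs $(s,t)$ are conjugate, through Garside elements of types $A_2$ and $A_3$. By (R1), one pair suffices. In types $D$ and $E$, apply (R2) to the three neighbors of the branch vertex.

In types $H$, take generators $a,b,c$ with $m_{a,b}=5$ and $m_{b,c}=3$. The rules give
\begin{align*}
\nu_{ab}(g)&=\nu_{ab}(gc)=\nu_{bc}(gc\Delta_{ab})^*=\nu_{cb}(gc\Delta_{ab}\Delta_{bc}\,a)^*\\
&=\nu_{ba}(gc\Delta_{ab}\Delta_{bc}\,a\Delta_{bc})=\nu_{ab}(gh),\qquad h=c\Delta_{ab}\Delta_{bc}\,a\Delta_{bc}\Delta_{ab}.
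\end{align*}
Write $h=c\,(a\cdot baba)(b\cdot cb)\,a\,(c\cdot bc)(b\cdot abab)$. Moving the first letter of each bracket to the front turns it into $a$. So
\[h=a^3\cdot acba\cdot bacbabca\cdot bab=a^3(acb)^5=a^3\Delta_{abc},\]
where we used $bacbabca=bc(ababa)c=bc(babab)c=(cbc)a(babc)$ and $bcb=cbc$. As $\Delta_{abc}$ commutes with $a$ and $b$, we get $\nu_{ab}(ga^3)=\nu_{ab}(g)$. By (R1) and (R2), $\nu_{bc}(gb^3)=\nu_{bc}(g)$. By (R4) the left side is $\nu_{bc}(g)^*$, as wanted.

Now let $m_{s,t}=3$. Let $\pi_1,\pi_2,\pi_3$ be the projections $\pi_s(g)$, $\pi_t(g)$, $\pi_t(gs)$. Replacing $g$ by $gst$ permutes them cyclically. With $\lambda=\lambda_{st}(g)$, the map $1+(\lambda-1)\pi_1$ conjugates $\pi_2$ to $\pi_3$. So the three traces $\tr\pi_i\pi_j$, $i\neq j$, have a common value $I$, and $I\neq0,1$ by Corollary~\ref{config}(2). A computation with $2\times2$ matrices gives
\[\tr\pi_1\pi_2\pi_3=I^2+I(1-I)/\lambda.\]
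This trace is cyclically invariant, so $\lambda_{st}(gst)=\lambda_{st}(g)$. Together with (R4), this makes $\lambda_{st}$ invariant under right multiplication by $\langle s,t\rangle$. By (R1) it equals $\lambda_{ts}$. It is then invariant under every other generator, by (R1) or (R3), so it is constant. Finally, (R2) and (R1) carry this constant to all edges.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cocycle}]
Put $T_a=1-(1+p)\pi_a$. By Lemma~\ref{constant}, $T_a^{\pm1}$ conjugates $\pi_b$ to $\pi_{a^{\pm1}ba^{\mp1}}$ whenever $a,b\in g\Sigma g^{-1}$. For a word $g$, let $T_g$ be the corresponding product of the $T_s^{\pm1}$. Induction on the length gives $T_g\pi_sT_g^{-1}=\pi_s(g)$. Each braid relation has the form $gsg^{-1}=s'$, so the $T_s$ define a representation of $A$. The span of the $L_s$, $s\in\Sigma$, is invariant and so contains every $L_a$. Hence generators $v_s$ of the $L_s$ form a basis.

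Write $T_sv_t=v_t-b_{st}v_s$. Then $b_{ss}=1+p$, and $b_{st}=0$ if $m_{s,t}=2$. Let $m=m_{s,t}\in\{3,5\}$ and restrict to $L_s+L_t$. There $\Delta_{st}$ swaps $L_s$ and $L_t$ and has determinant $(-p)^m$, so $(T_sT_t)^m=p^m$. Also $T_sT_t$ is not scalar and has determinant $p^2$. Its eigenvalues are therefore $p\zeta^{\pm1}$, with $\zeta^m=1\neq\zeta$. Taking the trace,
\[b_{st}b_{ts}=p(2+\zeta+\zeta^{-1}).\]
Let $\theta(q)=p$. On $\Bbbk$, let $\theta$ be the Galois conjugation if there is an edge with $\zeta=e^{\pm4\pi i/5}$, and the identity otherwise. As the graph is a tree, we can rescale the $v_s$ so that $b_{st}=\theta(H_q(e_s,e_t))$ for all $s,t$. This determines the basis up to a common scalar. Let $M(\omega)$ send $e_s$ to $v_s$.

The construction is canonical. So $\theta$ is invariant under both actions, hence constant by ergodicity, and $M$ has the stated equivariance. If $\ord p=0$, the powers of $T(s)$ are bounded, and $s$ is bounded on $V$. This contradicts Corollary~\ref{data}(2).
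\end{proof}

Composing the first action with the automorphism that inverts every generator keeps the projections $\pi_s$ and replaces $p$ by $p^{-1}$. It does not affect Theorem~\ref{self}. So we suppose that $\ord\theta(q)>0$. Then $\theta$ extends to a continuous endomorphism of $\K$.

\begin{lemma}\label{one}
We have $\ord\theta(q)=1$.
\end{lemma}

\begin{proof}
Exchanging the two actions in Proposition~\ref{cocycle}, we get $\theta'$ and $M'$ with
\[M'((g,h)\omega)=\rho(g)M'(\omega)\,\theta'\rho(h)^{-1}.\]
Then $N=M\cdot\theta(M')$ is invariant under the first action, so it is defined on a space of finite measure. For the second action it satisfies $\rho(s^k)=N(s^k\omega)\,\theta\theta'\rho(s^k)\,N(\omega)^{-1}$. The matrices $\rho(s^k)$ and $\theta\theta'\rho(s^k)$ move $\cO^n$ by $k+O(1)$ and $|\ord\theta(q)\cdot\ord\theta'(q)|\,k+O(1)$ respectively. By Poincar\'e recurrence the two slopes are equal.
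\end{proof}

\section{Standardizing a coupling}

The Burau representation need not be faithful, so we still have to return from $\K^n$ to $A$. We will find a canonical element of $A/\langle\delta\rangle$ whose lattice is $M(\omega)\cO^n$. It plays the role of a common standardizer for all the parabolic subgroups $A_X$, as seen through the coupling.

Lift $M$ to a measurable family of isomorphisms $M(\xi)\colon\K^n\to V_\xi$. Fix a chain, complete it with $X_0=\emptyset$ and $X_n=\Sigma$, and let $B=\langle c_{X_1},\dots,c_{X_{n-1}}\rangle$. The eigenlines of $T(B)$ are the images under $\theta$ of the lines $V_{X_i}\cap V^{X_{i-1}}$. As $\chi$ is non-degenerate on every coordinate subspace, they are spanned by a unitriangular basis $w_1,\dots,w_n$ of $\cO^n$. For $m\in\Z^n$, put
\[\Lambda_\xi(m)=M(\xi)\bigl(\textstyle\bigoplus_i q^{m_i}\cO w_i\bigr).\]
For $b\in B$, let $\kappa(b)\in\Z^n$ list the valuations of the eigenvalues of $T(b)$. Thus $\kappa(c_{X_k})$ is a positive multiple of $\epsilon_1+\dots+\epsilon_k$. For some integers $j(b,\xi)$ we have
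\begin{equation}\label{equiv}
b\Lambda_\xi(m)=\Lambda_{b\xi}\bigl(m+\kappa(b)+j(b,\xi)\one\bigr).
\end{equation}
A \textbf{flat} for the chain is a measurable family of walls $f_\xi\colon\Z^n\to L^{(0)}_\xi$, defined on an extension of the $B$-space $\Xi$, which has lattices $\Lambda_\xi(m)$ and the equivariance \eqref{equiv}.

\begin{lemma}\label{flats}
Every chain has a flat.
\end{lemma}

\begin{proof}
Take the fields $L^{(j)}$ of Proposition~\ref{tower}. By Lemma~\ref{unique}, the terms of their filtrations are sums of lines $M(\xi)\K w_i$. So the factors of $L^{(j)}$ are realized in the sums of these lines over the blocks of a partition of $\{1,\dots,n\}$. For a block $I$, write $\epsilon_I=\sum_{i\in I}\epsilon_i$.

By descending induction on $j$, we construct equivariant order preserving maps $f\colon\Z^n\to L^{(j)}$ with two properties. The direct sum of the lattices of $f(m)$ is $\Lambda_\xi(m)$. Adding $\epsilon_I$ to $m$ applies the automorphism of the factor with block $I$. For $j=n-1$, each factor is identified with the set of lattices in a line, and this defines $f$.

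Suppose that $f$ is given at level $j+1$. Then $f(m)$ is a germ of sequences $f(m)_t$ in $L^{(j)}$, constant in the factors that were not split. Let $I$ be the block on which $S$ acts. By Lemma~\ref{linear}(2), for large $t$ the lattice of $f(m)_t$ is $\Lambda_\xi(m+t\epsilon_I)$. Extend the sequence backwards as far as possible, keeping this property and the inequalities $f(m)_t\leq f(m)_{t+1}\leq\delta f(m)_t$. The extension is unique, because realizations are injective on intervals. Let $\tau(\xi,m)\in\Z\cup\{-\infty\}$ be its first time.

Adding $\one$ to $m$ does not change $\tau$, and adding $\epsilon_I$ lowers it by one. We may suppose that $I$ is constant. Choose $b\in B$ with $\kappa(b)\in N\epsilon_I+\Z\one$ and $N>0$. Equivariance gives $\tau(b\xi,m)=\tau(\xi,m)+N$. Since $b$ preserves a probability measure, $\tau=-\infty$.

The same argument applies to the first time from which $f(m)_t\leq f(m+\epsilon_i)_t$ always holds. So $m\mapsto f(m)_0$ is order preserving. By uniqueness of the extension, it has the other properties required at level $j$.
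\end{proof}

\begin{lemma}\label{vertex}
The element $f_\xi(0)$ depends only on the point of $\Xi$, and not on the chain or the flat.
\end{lemma}

\begin{proof}
It suffices to compare flats $f,f'$ for two chains that agree except possibly in their $k$-th member. We do so on the relatively independent product of the two extensions, where the $c_{X_i}$ with $i\neq k$ act. Restrict both flats to $\{m\mid m_k=m_{k+1}\}\cong\Z^{n-1}$. We get two walls with the same lattices, whose blocks are $\{k,k+1\}$ and singletons.

Let $D(m)$ be the least integer such that $f(m)\po f'(m)\delta^{D(m)}$, and let $I$ be a block. Modulo $\Z\one$, a positive multiple of $\epsilon_I$ equals $\kappa(b)$ for some $b$ in the acting group. By Poincar\'e recurrence, $D(m+t\epsilon_I)=D(m)$ for arbitrarily large positive and negative $t$. Along this line both walls are normal paths, so \eqref{normal} gives $D(m+t\epsilon_I)\leq D(m)$ for all $t$. As $m$ and $I$ are arbitrary, $D$ is constant.

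The same holds with $f$ and $f'$ exchanged. So the walls are parallel, and they are equal by Lemma~\ref{walls}.
\end{proof}

Changing the lift of $M$ multiplies $f_\xi(0)$ on the right by a power of $\delta$. We thus obtain a canonical measurable map $y\colon\Omega\to A/\langle\delta\rangle$, equivariant for the second action. Define
\[\varphi_\omega\colon\bar A\to A/\langle\delta\rangle,\qquad\varphi_\omega(g)=y((g^{-1},1)\omega).\]
Up to homothety, the lattice of $\varphi_\omega(g)$ is $M(\omega)T(g)\cO^n$. So, if $x\in A$ represents $\varphi_\omega(g)$, a multiple of $\rho(x)^{-1}M(\omega)T(g)$ lies in $\mathrm{GL}_n(\cO)$. Let $r_\omega(g)\in\mathrm{PGL}_n(\Bbbk)$ be its reduction modulo $q$. We fix once and for all a representative of each coset. Let $\mathcal R$ be the set of lines spanned by roots.

\begin{lemma}\label{roots}
If $x$ represents $\varphi_\omega(g)$ and $s\in\Sigma$, then $\varphi_\omega(gs^{\pm1})$ is represented by $xt^{\pm1}$ for some atom $t$. Moreover, $r_\omega(g)$ maps $\theta(\mathcal R)$ bijectively onto $\mathcal R$.
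\end{lemma}

\begin{proof}
We may take $g=1$. Take a flat $f$ for a chain with $X_1=\{s\}$, normalized so that $f(0)=x$. Here $w_1=e_s$ and $s\in B$, and $\kappa(s)=\epsilon_1$ by Lemma~\ref{one}. By equivariance, $f(\pm\epsilon_1)$ represents $\varphi_\omega(s^{\pm1})$. This gives the first claim, by Lemma~\ref{burau}(2).

Write $f(-\epsilon_1)=xt^{-1}$, and let $\beta$ be the root of $t$. Then $\rho(t)^{-1}\cO^n=\cO^n+q^{-1}\cO\beta$. Comparing this with $\Lambda_\xi(-\epsilon_1)$, we see that $r_\omega(1)$ sends $\Bbbk e_s$ to $\Bbbk\beta$.

Now $T(\delta)=\theta(q)\theta(\bar\delta)$, so $\varphi_\omega(\delta^j)$ and $\varphi_\omega(1)$ have homothetic lattices. By Lemma~\ref{burau}(3), $r_\omega(\delta^j)\in W\,r_\omega(1)\,\theta(\bar\delta)^j$. Hence $r_\omega(1)$ sends every line $\Bbbk\,\theta(\bar\delta^je_s)$ into $\mathcal R$. These are all the lines of $\theta(\mathcal R)$, and the two sets have the same size.
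\end{proof}

\begin{proposition}\label{countable}
Outside a null set, $\omega\mapsto\varphi_\omega$ takes countably many values.
\end{proposition}

\begin{proof}
A linear map fixing every root line is scalar, because the root system is irreducible. So $r_\omega(1)$ takes finitely many values. It suffices to show that $\varphi_\omega(1)$ and $r_\omega(1)$ determine $\varphi_\omega$.

Suppose that they agree for $\omega$ and $\omega'$. Then $M(\omega)^{-1}M(\omega')$ is represented by some $N\in\mathrm{GL}_n(\cO)$ with $N\equiv1$ modulo $q$. Put $N_g=T(g)^{-1}NT(g)$. We show by induction on the length of $g$ that $\varphi_\omega(g)=\varphi_{\omega'}(g)$, that $N_g\in\mathrm{GL}_n(\cO)$ and that $N_g\equiv1$.

Let $g'=gs^{\pm1}$. The matrix $N_g$ fixes every lattice between $q\cO^n$ and $\cO^n$, so it fixes $T(s)^{\pm1}\cO^n$. Hence $N_{g'}\in\mathrm{GL}_n(\cO)$, and $\varphi_\omega(g')$ and $\varphi_{\omega'}(g')$ have homothetic lattices. They are equal, by Lemmas~\ref{roots} and \ref{burau}(2).

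The reduction of $N_{g'}$ is unipotent, since $N_{g'}$ has the characteristic polynomial of $N$. It represents $r_\omega(g')^{-1}r_{\omega'}(g')$, so it permutes $\theta(\mathcal R)$, and some power of it is diagonalizable. In characteristic zero it must then be the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{self}]
The map $\omega\mapsto\varphi_\omega$ is equivariant for the action $((g,h)\varphi)(g')=h\varphi(g^{-1}g')$. Let $\varphi$ be a value whose fiber $\Omega_\varphi$ has positive measure, and let $D$ be its stabilizer in $\Gamma\times\Gamma$.

As $\Gamma$ acts freely on $A/\langle\delta\rangle$, the translates of $\Omega_\varphi$ by $1\times\Gamma$ are disjoint. So $\Omega_\varphi$ has finite measure. The group $D\cap(\Gamma\times1)$ preserves this set, so it is finite, and hence trivial. Thus both factors act freely on $(\Gamma\times\Gamma)/D$. Each orbit of a factor contributes the measure of $\Omega_\varphi$ to a fundamental domain of that factor. So there are finitely many orbits.

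Therefore $D$ is the graph of an isomorphism between finite index subgroups of $\Gamma$. Let $\Phi$ take the class of this isomorphism as its value on $\Omega_\varphi$. By Proposition~\ref{countable}, $\Phi$ is defined almost everywhere and is measurable. The stabilizer of $(g,h)\varphi$ is the conjugate of $D$ by $(g,h)$, so $\Phi((g,h)\omega)=h\Phi(\omega)g^{-1}$.
\end{proof}

By Theorem~\ref{furman}, this also completes the proof of Theorem~\ref{main}.

\begin{remark}\label{f4}
In type $F_4$ the generators form two conjugacy classes, and the Burau representation has two parameters. Their valuations could a priori differ. The substitution in Lemma~\ref{one} is then not available, and we leave this case open.
\end{remark}

\section*{References}

{\small\parindent0pt\parskip2pt

Adams, S. (1994). Boundary amenability for word hyperbolic groups and an application to smooth dynamics of simple groups. \emph{Topology} 33.

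Akemann, C. A. and Ostrand, P. A. (1976). Computing norms in group $C^*$-algebras. \emph{Amer. J. Math.} 98.

Bader, U., Furman, A. and Sauer, R. (2013). Integrable measure equivalence and rigidity of hyperbolic lattices. \emph{Invent. Math.} 194.

Bessis, D. (2003). The dual braid monoid. \emph{Ann. Sci. \'Ecole Norm. Sup.} 36.

Brady, T. and Watt, C. (2002). $K(\pi,1)$'s for Artin groups of finite type. \emph{Geom. Dedicata} 94.

Brady, T. and Watt, C. (2008). Non-crossing partition lattices in finite real reflection groups. \emph{Trans. Amer. Math. Soc.} 360.

Brieskorn, E. and Saito, K. (1972). Artin-Gruppen und Coxeter-Gruppen. \emph{Invent. Math.} 17.

Calvez, M. and Ito, T. (2014). Garside-theoretic analysis of Burau representations. arXiv:1401.2677.

Caprace, P.-E. and L\'ecureux, J. (2011). Combinatorial and group-theoretic compactifications of buildings. \emph{Ann. Inst. Fourier} 61.

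Carr, M. and Devadoss, S. (2006). Coxeter complexes and graph-associahedra. \emph{Topology Appl.} 153.

Cooper, D. and Long, D. D. (1998). On the Burau representation modulo a small prime. arXiv:math/9810191.

Cumplido, M. (2017). On the minimal positive standardizer of a parabolic subgroup of an Artin-Tits group. arXiv:1708.09310.

Cumplido, M., Gebhardt, V., Gonz\'alez-Meneses, J. and Wiest, B. (2019). On parabolic subgroups of Artin-Tits groups of spherical type. \emph{Adv. Math.} 352.

Cumplido, M. and Paris, L. (2019). Commensurability in Artin groups of spherical type. arXiv:1904.09461.

Furman, A. (1999). Gromov's measure equivalence and rigidity of higher rank lattices; Orbit equivalence rigidity. \emph{Ann. of Math.} 150.

Guirardel, V. and Horbez, C. (2021). Measure equivalence rigidity of $\mathrm{Out}(F_N)$. Preprint.

Horbez, C. and Huang, J. (2020). Boundary amenability and measure equivalence rigidity among two-dimensional Artin groups of hyperbolic type. Preprint.

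Kida, Y. (2010). Measure equivalence rigidity of the mapping class group. \emph{Ann. of Math.} 171.

Kida, Y. (2011). Rigidity of amalgamated free products in measure equivalence. \emph{J. Topol.} 4.

Soroko, I. (2021). Artin groups of types $F_4$ and $H_4$ are not commensurable with that of type $D_4$. \emph{Topology Appl.} 300.

Steinberg, R. (1959). Finite reflection groups. \emph{Trans. Amer. Math. Soc.} 91.

}

\end{document}
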